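\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FL}{\mathcal{FL}^-}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Spc}{\mathrm{Spin}^c}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Floer lasagna modules of closed $4$-manifolds]{Floer lasagna modules and the Ozsv\'ath--Szab\'o invariants of closed $4$-manifolds}
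\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Floer lasagna module built from link Floer homology over $\F_2[U,V]$. For every closed simply connected $4$-manifold with $b^+>1$, and in every homology class, we compute the ideal generated by the images of its degree zero homomorphisms to $\F_2[U,V]$. The answer is an explicit formula in the Ozsv\'ath--Szab\'o mixed invariant. It follows that the module detects whether the mod $2$ mixed invariant vanishes, and that it distinguishes infinitely many smooth structures on the $K3$ surface. We also obtain a converse to the adjunction inequality for $\nu^+$.
\end{abstract}
\maketitle

\section{Introduction}

In \cite{MWW}, Morrison, Walker and Wedrich showed how a functorial homology theory for links in $S^3$ gives an invariant of smooth $4$-manifolds. One takes surfaces in the complement of finitely many $4$-balls, labels their boundary links by homology classes, and imposes the relations that hold inside larger balls. For Khovanov--Rozansky homology the result is the skein lasagna module. Manolescu and Neithalath \cite{MN} described it for $2$-handlebodies by cabling the attaching link, and Ren and Willis \cite{RW} used it to distinguish exotic $4$-manifolds with boundary.

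Chen \cite{Chen} applied the construction to $\widehat{\mathit{HFL}}$, with the cobordism maps of Zemke \cite{ZemLink}, and obtained the \emph{Floer lasagna module}. He proved a $2$-handle formula and a vanishing theorem, and asked for the kernel and cokernel of the evaluation map to the Floer homology of the boundary. Computations for knot traces and nonvanishing results have since been given by McCulloch \cite{McC}, by Alishahi, Gorsky and Liu (see the account in \cite[Section 1]{Zhu}), and by Zhu \cite{Zhu}. We know of no result in the literature in which a Floer lasagna module detects an exotic smooth structure.

In this paper we keep both variables of link Floer homology, and show that the resulting module sees the Ozsv\'ath--Szab\'o invariant of a closed $4$-manifold. Let $\F=\F_2$ and $R=\F[U,V]$, with $U$ and $V$ in bidegrees $(-2,0)$ and $(0,-2)$. For a closed $4$-manifold $X$ and $\alpha\in H_2(X)$, the lasagna construction gives a bigraded $R$-module $\FL(X,\alpha)$; see Definition \ref{def:module}. We consider the ideal
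\[
I(X,\alpha)=\sum_{f}\operatorname{im} f\ \subset R,
\]
where $f$ runs over the bidegree-preserving $R$-linear maps $\FL(X,\alpha)\to R$. It depends only on the isomorphism type of the bigraded module.

Suppose $X$ is simply connected and $b^+(X)>1$. For $\s\in\Spc(X)$, let $\Phi(\s)\in\F$ be the mixed invariant of \cite{OS06}, write $\s-\alpha$ for $\s-PD(\alpha)$, and put
\[
n(\s)=1+\frac{c_1(\s)^2-2\chi(X)-3\sigma(X)}{8}.
\]
Thus $\Phi(\s)=0$ unless $n(\s)$ is a positive integer. Let $S(\alpha)$ be the finite set of those $\s$ for which $n(\s)>0$, $n(\s-\alpha)>0$ and $\Phi(\s)\ne\Phi(\s-\alpha)$.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, oriented, simply connected smooth $4$-manifold with $b^+(X)>1$. Then for every $\alpha\in H_2(X)$,
\[
I(X,\alpha)=\bigcap_{\s\in S(\alpha)}\bigl(U^{n(\s)},\,V^{n(\s-\alpha)}\bigr),
\]
where the empty intersection is $R$.
\end{theorem}

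The left side is defined using only links in $S^3$ and surfaces in $X$. Its definition involves no $\Spc$ structure on $X$, no admissible cut, and no Floer homology of other $3$-manifolds. Moreover, every evaluation map $\FL(X,\alpha)\to R$ is zero (Remark \ref{rem:ev}). So, in the terms of Chen's question, all of this information lies in the kernel of evaluation.

When $\Phi\not\equiv0$, put $\|\alpha\|=\max\{\langle c_1(\s),\alpha\rangle:\Phi(\s)\neq0\}$. We say that $X$ and $X'$ have \emph{isomorphic modules} if there is an isometry $\varphi\colon H_2(X)\to H_2(X')$ with $\FL(X,\alpha)\cong\FL(X',\varphi\alpha)$ as bigraded $R$-modules for all $\alpha$.

\begin{theorem}\label{thm:exotic}
For $X$ as in Theorem \ref{thm:main}, the isomorphism class of the module determines whether $\Phi\equiv 0$. If $\Phi\not\equiv0$, it determines $\|\alpha\|$ for every $\alpha$ with $\alpha^2\geq0$. There are infinitely many smooth manifolds homeomorphic to the $K3$ surface whose modules are pairwise non-isomorphic.
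\end{theorem}

There is also a consequence which does not mention lasagna modules. Say that a knot $J\subset S^3=\partial B$, for a $4$-ball $B\subset X$, \emph{represents} $\alpha$ if it bounds a smooth disk in $X\setminus\operatorname{int}B$ in the class $\alpha$. Equivalently, $\alpha$ is the class of a PL sphere whose only singularity is the cone on $J$. Let $I(J)\subset R$ be spanned by the monomials $U^aV^b$ such that the knot Floer homology of $J$ over $R$ has a non-torsion class in bidegree $(-2a,-2b)$. This ideal encodes the concordance invariants $V_i(J)$, and the invariant $\nu^+(J)$ of Hom and Wu \cite{HW} is the least $b$ with $V^b\in I(J)$.

\begin{theorem}\label{thm:knots}
Let $X$ be as in Theorem \ref{thm:main}. Every knot $J$ representing $\alpha$ satisfies $I(J)\subset I(X,\alpha)$. If $X$ has a handle decomposition without $1$-handles, then equality holds for some $J$ representing $\alpha$. If in addition $\Phi\not\equiv0$, $X$ has simple type and $\alpha^2+\|\alpha\|>0$, then
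\[
\min\{\,2\nu^+(J)-2 : J\text{ represents }\alpha\,\}=\alpha^2+\|\alpha\| .
\]
\end{theorem}

Here simple type means that $n(\s)=1$ whenever $\Phi(\s)\ne0$.

The inclusion $\subset$ in Theorem \ref{thm:main} is a form of the adjunction inequality. The closest earlier result is the bound in terms of $\nu^+$ of Manolescu, Marengon and Piccirillo \cite[Theorem 1.1]{MMP}; see also Borodzik and Livingston \cite{BL} for singular spheres in $\mathbb{CP}^2$. Our proof compares the specializations $U=1$ and $V=1$ of one link cobordism map, as Zemke does to derive adjunction relations in \cite{ZemGr}. The idea of measuring a lasagna module against a localized theory comes from the lasagna $s$-invariant of \cite{RW}.

The reverse inclusion is the main point, since it requires us to construct fillings from the vanishing of $4$-manifold invariants. We show that a knot Floer class which is killed by all the maps of a $2$-handle cobordism is already killed by suitable crossing changes along the attaching circles (Proposition \ref{prop:many}). These crossing changes play the role of the cables in \cite{MN,Chen}. The $1$- and $3$-handles are dealt with by finger moves and blow-ups.

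Our results concern the version over $R$, and we make no claim about the hat version. The following also remains open.

\begin{question}
Is there an analogue of Theorem \ref{thm:main} for $b^+=1$? Does a version of the module with more variables determine every value of $\Phi$?
\end{question}

\textbf{Organization of the paper.} Section \ref{sec:def} defines the module and identifies $I(X,\alpha)$ with the image of a single map. Section \ref{sec:mixed} expresses the mixed invariant through link cobordism maps. Section \ref{sec:twist} treats $2$-handles, and Section \ref{sec:proof} computes the ideal and constructs the knots. Section \ref{sec:ex} contains examples and finishes the proofs of Theorems \ref{thm:exotic} and \ref{thm:knots}.

\section{Floer lasagna modules over $\F[U,V]$}\label{sec:def}

\subsection{Link Floer homology and cobordism maps}
Manifolds are smooth, compact and oriented, and singular homology has integer coefficients. When we remove a codimension zero submanifold, we remove only its interior.

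A \emph{multi-based link} $\mathbb{L}=(L,\w,\z)$ in a closed $3$-manifold $Y$ is an oriented link which meets every component of $Y$, with alternating $\w$- and $\z$-basepoints on each of its components. Let $C(Y,\mathbb L)$ be the link Floer complex over $R$, summed over $\Spc$ structures, in which a disk has weight $U^{n_\w}V^{n_\z}$. We put $C(\emptyset)=R$. We write $\mathit{HFL}^-(Y,\mathbb L)$ for the homology of $C(Y,\mathbb L)$, and $H(Y,\mathbb L;M)$ for its homology with coefficients in a module $M$. We will use the modules
\[
R^U=R[U^{-1}],\quad R^V=R[V^{-1}],\quad R^\infty=R[U^{-1},V^{-1}],\quad E=R^\infty/(R^U+R^V).
\]
The monomials $U^{-i}V^{-j}$ with $i,j\ge1$ form a basis of $E$. For a free complex $C$ we write $C^U,C^V,C^\infty$ for its localizations, so that $C^U\cap C^V=C$.

In a \emph{decorated link cobordism} $(W,\Sigma)$, the surface $\Sigma$ is cut into subsurfaces $\Sigma_\w\supset\w$ and $\Sigma_\z\supset\z$ by a dividing set. This set meets every component of $\Sigma$, and it has one endpoint between any two adjacent basepoints. Unless we say otherwise, knots carry two basepoints, disks carry one dividing arc, and annuli $J\times[0,1]$ carry two vertical arcs. Zemke associates a chain map $F_{W,\Sigma,\s}$ to each $\s\in\Spc(W)$. We use the following properties.

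\begin{enumerate}
\item[(P1)] \cite[Theorems A, B]{ZemLink} The maps are diffeomorphism invariants up to chain homotopy, and $F_{W_2,\Sigma_2,\s_2}\circ F_{W_1,\Sigma_1,\s_1}\simeq\sum_{\s|W_i=\s_i}F_{W_1\cup W_2,\Sigma_1\cup\Sigma_2,\s}$. Before cutting along a hypersurface, we isotope the dividing set to meet every component of the new boundary link.

\item[(P2)] \cite[Theorem C, Corollary D]{ZemLink}, \cite{ZemGraph} Setting $V=1$ turns $C(Y,\mathbb L)$ into $\mathit{CF}^-(Y,\w)$, and $F_{W,\Sigma,\s}$ into the graph cobordism map of $\s$ and a ribbon $1$-skeleton $\Gamma_\w$ of $\Sigma_\w$. Setting $U=1$ gives the graph map of $\s-PD[\Sigma]$ and a skeleton $\Gamma_\z$ of $\Sigma_\z$. Graph maps satisfy the composition law. They are unchanged by isotopy, and by attaching to the graph a \emph{trivial strand}, that is, an edge with a free end. A path induces the Ozsv\'ath--Szab\'o map $F^-_{W,\s}$. A \emph{cap}, that is, an edge from an incoming basepoint to a free end, induces the free destabilization $S^-$, which is onto on homology.

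\item[(P3)] \cite[Theorem 1.4]{ZemGr} If $\partial W$ is a union of homology spheres, the complexes have a bigrading $(\gr_\w,\gr_\z)$, and $F_{W,\Sigma,\s}$ shifts $\gr_\w$ by
\[
\tfrac14\bigl(c_1(\s)^2-2\chi(W)-3\sigma(W)\bigr)+\chi(\Sigma_\w)-\tfrac12|\w| ,
\]
where $|\w|$ counts the $\w$-basepoints on all of $\partial W$. The shift of $\gr_\z$ is obtained by using $\z$ and $\s-PD[\Sigma]$. The normalization is such that $\mathit{HF}^-(S^3,\w)$, which is free, has exactly one generator in the lowest degree $-\frac12(|\w|-1)$.

\item[(P4)] The map $F^\infty_{W,\s}$ is zero on homology if $b^+(W)>0$ \cite[Lemma 8.2]{OS06}. It is an isomorphism if $W$ is a cobordism between homology spheres with $b_1(W)=b^+(W)=0$ \cite[Section 9]{OS03}.
\end{enumerate}

In a homology sphere, setting $V=1$ identifies each Alexander graded piece of $C^V$ with $\mathit{CF}^-(Y,\w)$, and each such piece of $C^\infty$ with $\mathit{CF}^\infty(Y,\w)$. Hence a homogeneous cycle in $C^V$ or $C^\infty$ is a boundary exactly when its reduction is one. The same holds for $U=1$.

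For $\ft\in\Spc(\#^\ell\CPb)$, let $p(\ft)=-\frac18(c_1(\ft)^2+\ell)\geq0$. We also have the blow-up formula:
\begin{enumerate}
\item[(P5)] If $W$ is blown up away from $\Sigma$, the map for $\s\#\ft$ is homotopic to $(UV)^{p(\ft)}F_{W,\Sigma,\s}$. For graph maps over $\F[U]$ the factor is $U^{p(\ft)}$.
\end{enumerate}
Indeed, we may blow up inside a small ball centered on the dividing set, or on the graph. The blown-up ball contributes a scalar, which is nonzero by (P2) and (P4), and is then determined by (P3).

\subsection{The module and its gradings}
The following is the definition of \cite{Chen}, with $\mathit{HFL}^-$ in place of $\widehat{\mathit{HFL}}$.

\begin{definition}\label{def:module}
A \textbf{filling} $\mathcal F$ of a closed connected $4$-manifold $X$ consists of disjoint balls $B_1,\dots,B_k\subset X$ with $k\geq1$, multi-based links $\mathbb L_i\subset\partial B_i$, a decorated link cobordism $(X\setminus\bigcup B_i,\Sigma)$ from $\bigsqcup(\partial B_i,\mathbb L_i)$ to $\emptyset$, and labels $v_i\in\mathit{HFL}^-(\partial B_i,\mathbb L_i)$.

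The \textbf{Floer lasagna module} $\FL(X)$ is the $R$-module generated by fillings, modulo isotopy, $R$-multilinearity in the labels, and the following relation. Suppose a ball $B$ contains some of the $B_i$ in its interior and is disjoint from the others, and that $\partial B$ cuts $\Sigma$ transversely in a multi-based link. Then the balls inside $B$ may be replaced by $B$, labeled by the image of their labels under the cobordism map of $\Sigma\cap B$.
\end{definition}

The class $[\Sigma]\in H_2(X,\bigcup B_i)=H_2(X)$ is preserved by the relations, so $\FL(X)=\bigoplus_\alpha\FL(X,\alpha)$. For homogeneous labels we set
\begin{equation}\label{eq:gr}
\gr_\w(\mathcal F)=\sum_i\gr_\w(v_i)+\chi(\Sigma_\w)-\tfrac12|\w|+\tfrac12(k-2),
\end{equation}
and we define $\gr_\z(\mathcal F)$ in the same way. The relations are homogeneous by (P3). We write $C_\Sigma=\bigotimes_iC(\partial B_i,\mathbb L_i)$, with its bigrading shifted as in \eqref{eq:gr}, and $F_{X,\Sigma,\s}\colon C_\Sigma\to R$ for the cobordism map of $(X\setminus\bigcup B_i,\Sigma)$.

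\subsection{The augmentation}
Homotopic graphs in a $4$-manifold are isotopic. We will often use one consequence of this: in a simply connected $4$-manifold, a union of disjoint balls and a graph lies in the interior of a ball.

Given a filling, embed the balls $B_i$ disjointly in $S^4$, preserving orientations, and extend to an embedding of the abstract ribbon graph $\Gamma_\w$. This embedding is unique up to isotopy. It therefore defines a graph map $\eps_\w\colon C_\Sigma|_{V=1}\to\F[U]$. In the same way, $\Gamma_\z$ defines $\eps_\z\colon C_\Sigma|_{U=1}\to\F[V]$.

\begin{lemma}\label{lem:eps}
There is a unique bidegree-preserving $R^\infty$-linear map $\eps\colon H_*(C_\Sigma^\infty)\to R^\infty$ which reduces to $\eps_\w$ at $V=1$. It reduces to $\eps_\z$ at $U=1$. It sends cycles of $C_\Sigma^V$, $C_\Sigma^U$ and $C_\Sigma$ into $R^V$, $R^U$ and $R$ respectively, and it induces a map $\eps\colon\FL(X)\to R$.
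\end{lemma}

\begin{proof}
A homogeneous element of $R^\infty$ is determined by its bidegree and its value at $V=1$. This gives uniqueness.

Extend the embedding of the balls to a generic immersion of $\Sigma$ in $S^4\setminus\bigcup B_i$, with double points away from the skeleta, and blow up the double points. We get an embedded copy $\Sigma^*$ of $\Sigma$ in $N\setminus\bigcup B_i$, where $N=\#^\ell\CPb$. Call it a \emph{model} for $\Sigma$. Choose $\ft$ with $p(\ft)=0$, and let $p'=p(\ft-PD[\Sigma^*])$. By (P3), the map $\eps=V^{-p'}F_{N,\Sigma^*,\ft}$ preserves the bidegree. By (P2) and (P5), its reductions are $\eps_\w$ and $\eps_\z$. These take values in $\F[U]$ and $\F[V]$ on the minus complexes, which gives the three inclusions.

Finally, suppose $\mathcal F'$ is obtained from $\mathcal F$ by passing to a larger ball $B$. A model for $\mathcal F'$ together with $\Sigma\cap B$ is a model for $\mathcal F$. So $\eps(\mathcal F)=\eps(\mathcal F')$ by (P1).
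\end{proof}

\begin{lemma}\label{lem:trace}
If $X$ is simply connected, then $I(X,\alpha)=\eps(\FL(X,\alpha))$.
\end{lemma}

\begin{proof}
Let $f\colon\FL(X,\alpha)\to R$ preserve the bidegree. It suffices to show that $f(\mathcal F)\in\{0,\eps(\mathcal F)\}$ for every filling with homogeneous labels.

Call a filling \emph{simple} if it has one ball and $\Gamma_\w$ consists of caps. For such a filling, the shift \eqref{eq:gr} puts one generator of $\mathit{HF}^-(S^3,\w)$ in degree $0$ and all the others in positive degrees. So there is only one nonzero degree-preserving map from this module to $\F[U]$. It is $\eps_\w$, because $S^-$ is onto. On the labels of a simple filling, the reduction of $f$ at $V=1$ is thus $0$ or $\eps_\w$, and $f$ is $0$ or $\eps$.

For general $\mathcal F$, it is now enough to find a simple $\mathcal F'$ in the class $\alpha$ with $V^j\mathcal F=V^{j'}\mathcal F'$ for some $j,j'$. Since $\Sigma_\w$ is a neighborhood of a graph, there is a ball $B$ containing $\Sigma_\w$ and all the $B_i$ in its interior. We may assume that $\partial B$ meets $\Sigma$ transversely in a nonempty link $L$. Attach oriented tubes to $\Sigma_\z$ inside $B$ to obtain a surface $\Sigma'$ with $\Sigma'\cap B$ connected. Let $\mathcal F'$ be the resulting filling, with the same labels.

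Push fingers of $\Sigma_\w$ along $\Sigma$, avoiding the feet of the tubes, until they meet every component of $L$. Then $\mathcal F$ and $\mathcal F'$ are equivalent to fillings with the single ball $B$ and the same decorated surface. By (P2), the two new labels have the same reduction at $V=1$. They are homogeneous, so $V^j\mathcal F=V^{j'}\mathcal F'$. On the other hand, since $\Sigma'\cap B$ is connected, on $\Sigma'$ we may instead use one finger for each component of $L$, which stays inside $B$ until its tip crosses that component. Hence $\mathcal F'$ is equivalent to a simple filling.
\end{proof}

\section{The mixed invariant as a link cobordism map}\label{sec:mixed}

From now on, $X$ is as in Theorem \ref{thm:main}.

\begin{definition}
A \textbf{\v Cech cycle} in a bigraded free complex $C$ is a triple $(x,y,h)$, where $x\in C^V$ and $y\in C^U$ are cycles of the same bidegree, and $h\in C^\infty$ is homogeneous with $\partial h=x+y$. Its \textbf{obstruction class} is $[h]\in H_*(C\otimes E)$.
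\end{definition}

Homogeneous chain maps act on \v Cech cycles, compatibly with obstruction classes.

\begin{lemma}\label{lem:lift}
If $r\in R$ is a monomial and $r[h]=0$, then $rx$ is homologous in $C^V$ to a cycle of $C$.
\end{lemma}

\begin{proof}
Write $rh=\partial g+x'+y'$ with $g\in C^\infty$, $x'\in C^V$ and $y'\in C^U$. Then $rx+\partial x'=ry+\partial y'$ lies in $C^V\cap C^U=C$.
\end{proof}

Define $e(\s,\alpha)\in E$ to be $U^{-n(\s)}V^{-n(\s-\alpha)}$ if $\s\in S(\alpha)$, and $0$ otherwise. The right side of Theorem \ref{thm:main} is then the monomial ideal
\[
\mathfrak a=\{r\in R: r\,e(\s,\alpha)=0\text{ for all }\s\}.
\]

\begin{proposition}\label{prop:mixed}
Let $\Sigma$ be the surface of a filling in the class $\alpha$, and let $(x,y,h)$ be a \v Cech cycle in $C_\Sigma$. Then $\eps(x)=\eps(y)$ lies in $R$, and for every $\s\in\Spc(X)$,
\[
F_{X,\Sigma,\s}[h]=\eps(x)\,e(\s,\alpha)\quad\text{in }E .
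\]
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:eps}.

\emph{The cut.} The intersection form of $X$ has an orthogonal summand $\Lambda$ which is $\langle1\rangle$ or a hyperbolic plane. This follows from the classification of indefinite forms, or from \cite{Don} in the definite case. After handle slides, the $0$- and $1$-handles of $X$ and some of its $2$-handles form a submanifold $X_2$ with $H_1(X_2)=0$ and $H_2(X_2)=\Lambda$. Put $X_1=X\setminus X_2$. Then $Y=\partial X_1$ is a homology sphere and $b^+(X_i)>0$, so $Y$ is an admissible cut.

Choose a ball $B$ containing the $B_i$, $\Gamma_\w$ and $\Gamma_\z$. As $X_2$ is a neighborhood of a $2$-complex, we may assume that it misses $B$ and meets $\Sigma$ in a nonempty union of small disks. Isotope the dividing set, away from the skeleta, so that it crosses each of these disks in one arc. Then $F_{X,\Sigma,\s}\simeq F_2\circ F_1$, where $F_i$ is the map of the part of $\Sigma$ in $X_i$.

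\emph{The two halves.} In $X_2$ the $\w$-skeleton consists of caps. In $X_1$ it consists of $\Gamma_\w$ and one edge from $\Gamma_\w$ to each $\w$-basepoint of $Y$. Let $S$ be the composite of the maps $S^-$ at all but one of these basepoints. Composing with $S$ turns all but one of the new edges into trivial strands. The remaining edge can be isotoped to cross $\partial B$ once. Hence
\begin{equation}\label{eq:halves}
S\circ F_1|_{V=1}\simeq F^-_{X_1,\s}\circ\eps_\w,\qquad F_2|_{V=1}\simeq F^-_{X_2,\s}\circ S,
\end{equation}
where $X_1$ and $X_2$ are punctured and viewed as cobordisms $S^3\to Y\to S^3$. The same holds at $U=1$, with $\eps_\z$ and $\s-\alpha$.

Both $F_1$ and $F_2$ vanish on the homology of the $\infty$-complexes. For $F_2$ this follows from \eqref{eq:halves} and (P4). For $F_1$, take the union of the $\w$-skeleton, the boundary of $X_1\setminus\bigcup B_i$, and enough arcs to make it connected. Let $Z$ be the complement of a regular neighborhood of this union. Then $b^+(Z)>0$, and a $\Spc$ structure on $X_1$ is determined by its restriction to $Z$. Add a trivial strand ending in $Z$. The composition law shows that $F_1|_{V=1}$ factors through the tensor product with $F^-_{Z,\s}(1)$, and this class is zero in $\mathit{HF}^\infty(\partial Z)$ by (P4).

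\emph{The computation.} Choose homogeneous $a,b\in C^\infty(Y,\Sigma\cap Y)$ with $\partial a=F_1x$ and $\partial b=F_1y$. Then $F_1h+a+b$ is a cycle, so $F_2$ sends it to $0\in R^\infty$. Thus
\begin{equation}\label{eq:sum}
F_2F_1h=F_2a+F_2b .
\end{equation}
Recall the definition of the mixed invariant \cite[Sections 8, 9]{OS06}. If $a'\in\mathit{CF}^\infty(Y)$ has boundary in $\mathit{CF}^-(Y)$, and $\partial a'$ represents $F^-_{X_1,\s}(g)$ for some $g\in\F[U]$, then
\[
F^\infty_{X_2,\s}(a')\equiv g\,\Phi(\s)\,U^{-n(\s)}\pmod{\F[U]}.
\]
By \eqref{eq:halves}, this applies to $a'=S(a|_{V=1})$ and $g=\eps_\w(x|_{V=1})$. The homotopies in \eqref{eq:halves} are defined over $\F[U]$, so $F^\infty_{X_2,\s}(a')\equiv(F_2a)|_{V=1}$ modulo $\F[U]$. By (P3), the bidegree of $F_2a$ exceeds that of $x$ by $(2n(\s),2n(\s-\alpha))$. Therefore
\[
F_2a\equiv\eps(x)\,\Phi(\s)\,U^{-n(\s)}V^{-n(\s-\alpha)}\pmod{R^V}.
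\]
In the same way,
\[
F_2b\equiv\eps(y)\,\Phi(\s-\alpha)\,U^{-n(\s)}V^{-n(\s-\alpha)}\pmod{R^U}.
\]
Substituting in \eqref{eq:sum} gives the result.
\end{proof}

\begin{corollary}\label{cor:upper}
$I(X,\alpha)\subset\mathfrak a$.
\end{corollary}

\begin{proof}
For a homogeneous cycle $v\in C_\Sigma$, apply Proposition \ref{prop:mixed} to $(v,v,0)$. This gives $\eps(v)\in\mathfrak a$. Now use Lemma \ref{lem:trace}.
\end{proof}

\begin{remark}\label{rem:ev}
The proof shows that $F_{X,\Sigma,\s}$ vanishes on all cycles of $C_\Sigma^\infty$. In particular, the evaluation maps $\FL(X,\alpha)\to R$ which it induces are zero.
\end{remark}

\section{Adding $2$-handles and twisting}\label{sec:twist}

\subsection{Two surgery results}
Let $K\cup J$ be a two-component link in a homology sphere $Y$, and let $Y_j$ be the result of $j$-surgery on $K$. Let $Z_j\colon Y_j\to Y$ and $G_j\colon Y_{j-1}\to Y_j$ be the usual $2$-handle cobordisms. They contain the product annulus on $J$, which we omit from the notation. Call an $R$-module \emph{finite} if it has finite dimension over $\F$, and $U$ and $V$ act nilpotently on it.

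We need two theorems of Ozsv\'ath and Szab\'o in the presence of the extra knot $J$. In each case we explain why the basepoints of $J$ do not affect their proof.

\begin{proposition}\label{prop:triangle}
Let $M$ be finite. Only finitely many $\Spc$ structures on $G_j$ and $Z_j$ give nonzero maps with coefficients in $M$, and the sums of these maps form an exact sequence
\[
H(Y_{j-1},J;M)\xrightarrow{F_{G_j}}H(Y_j,J;M)\xrightarrow{F_{Z_j}}H(Y,J;M).
\]
\end{proposition}

\begin{proof}
This is the surgery exact triangle of \cite[Section 4]{OS05}; compare \cite[Theorem 8.2]{OS04} and \cite[Proposition 4.1]{AGL}. Since $J$ avoids the surgery torus, there is an admissible Heegaard multi-diagram in which the two basepoints of $J$ lie in one component of the complement of the three surgery systems $\boldsymbol\beta,\boldsymbol\gamma,\boldsymbol\delta$. Every polygon without an $\boldsymbol\alpha$-edge then has $n_w=n_z$. So the model counts of triangles and rectangles are the usual ones, with $UV$ in place of $U$. With coefficients in $M$, all sums are finite by admissibility, and the triangle detection lemma applies as in \cite{OS05}.
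\end{proof}

Next, give the two basepoints of $K$ their own variables $u,v$. Then $C(Y,K\cup J)$ is a complex over $R[u,v]$, and (P1) and (P3) continue to hold. Put $\mathfrak m=(U,V,u,v)$. Let $E'$ be the analogue of $E$ for $\F[u,v]$, and let $E'_0\subset E'$ be spanned by the $(uv)^{-i}$ with $i\geq1$.

Attach a $(-m)$-framed $2$-handle along the $(-m)$-framed push-off of $K$. In the resulting cobordism $W_m\colon Y\to Y_{-m}$, the product annuli carry $K\cup J$ to $O\sqcup J$, where $O$ is a split unknot. By \cite[Section 7]{ZemLink}, the complex $C(Y_{-m},O\sqcup J)$ is the mapping cone of $uv+UV$ acting on $C(Y_{-m},J)[u,v]$. The death map $\mathcal D$, which caps off $O$, is the projection of the cone onto its source. The elements with coefficients in $M\otimes_\F E'_0$ form one Alexander graded piece for $O$. We call it the \emph{diagonal summand} of $H(Y_{-m},O\sqcup J;M\otimes_\F E')$.

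\begin{proposition}\label{prop:large}
Let $M$ be finite and $m$ sufficiently large. Then the diagonal summand is contained in the sum of the images of the maps
\[
F_{W_m,\mathfrak x}\colon H(Y,K\cup J;M\otimes_\F E')\to H(Y_{-m},O\sqcup J;M\otimes_\F E'),\qquad\mathfrak x\in\Spc(W_m).
\]
\end{proposition}

\begin{proof}
This is the large negative surgery theorem \cite[Theorem 4.1]{OS04}; see \cite{MO} for the large surgery argument on multi-pointed diagrams. Take a diagram for $K\cup J$ in which $\beta_1$ is a meridian of $K$, with the basepoints of $K$ on its two sides. Replace $\beta_1$ by a longitude winding along $\beta_1$ to realize the framing $-m$. The resulting triple defines the maps $F_{W_m,\mathfrak x}$.

Fix $\ft\in\Spc(Y_{-m})$. For large $m$, we can position $\beta_1$ in the winding region so that all generators in $\ft$ are supported in that region. The small triangles in a suitable $\mathfrak x$ then give a bijection $\mathbf x\mapsto\mathbf x'$ from the generators for $K\cup J$ to the generators in $\ft$. These triangles avoid the basepoints of $J$, so each has weight $u^av^b$ with $\min(a,b)=0$. They therefore match the basis $\mathbf x\otimes u^{-i-a}v^{-i-b}$ of one Alexander graded piece for $K$ with the basis $\mathbf x'\otimes(uv)^{-i}$, where $i\ge1$.

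Modulo $(U,V)$, all other triangles are of higher order in the area filtration, exactly as in \cite{OS04}. So $F_{W_m,\mathfrak x}$ is an isomorphism between these two pieces when $M=R/(U,V)$. The case of a finite $M$ follows by induction on its dimension.
\end{proof}

\subsection{Twistings}

\begin{definition}
Let $J$ be a knot in a $3$-manifold $\Omega$. A \textbf{twisting} $J\rightsquigarrow J'$ in $\Omega$ is a finite sequence of isotopies and of insertions of a right-handed full twist into two oppositely oriented strands of the knot.
\end{definition}

Each insertion is a $(-1)$-surgery on a small circle having linking number zero with the knot. A twisting thus gives an annulus from $J$ to $J'$ in a blow-up of $\Omega\times[0,1]$, whose intersection number with each exceptional sphere is zero. Fix $\ft$ with $p(\ft)=0$. For every closed $3$-manifold containing $\Omega$, possibly with other link components outside $\Omega$, we obtain a cobordism map. We denote all these maps by $c$.

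By (P1), $c$ commutes up to homotopy with the map of any cobordism which is a product over $\Omega$. In a homology sphere, $c$ preserves the bidegree by (P3), and it is an isomorphism on $H_*(C^\infty)$ by (P2) and (P5).

Fix a $3$-ball $\mathcal B\subset Y$ meeting $K\cup J$ in a trivial tangle, with one arc of $K$ and one arc of $J$. Call a twisting in $\mathcal B\setminus K$ \emph{local} if $J'$ is isotopic to $J$ by an isotopy supported in $\mathcal B$, which is allowed to cross $K$.

\begin{lemma}\label{lem:nil}
For every $d\geq1$ there is a local twisting for which the map $c\colon C(Y,K\cup J)\to C(Y,K\cup J')$ is homotopic to a map with all matrix entries in $\mathfrak m^d$.
\end{lemma}

\begin{proof}
Let $T_q$ be the plat closure of the $4$-braid $(\sigma_2^2\sigma_1^2)^q\sigma_2^{-2q}$, where the $\sigma_i$ are right-handed and adjacent strands are oppositely oriented. It has two unknotted components: $P_q$, made of strands $1$ and $2$, and $A$, made of strands $3$ and $4$.

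For $q\geq1$, the link $T_q$ bounds a linear plumbing of $2q+1$ annuli. The symmetrized Seifert matrix is tridiagonal, with diagonal $(2,\dots,2,-2q)$ and off-diagonal entries $1$. This matrix is nondegenerate and has signature $2q-1$. So $T_q$ is a non-split two-bridge link, and in particular it is alternating. Put $\delta=\frac12(\gr_\w+\gr_\z)$. By \cite[Theorem 1.3]{OS08}, the group $\widehat{\mathit{HFL}}(T_q)$ is supported in the single grading $\delta=q-\frac12$.

Deleting the factors $\sigma_1^2$ turns $T_q$ into an unlink $A\cup P_0$. Form the connected sum of $A$ with $K$ inside a ball $\mathcal B'\subset\mathcal B$ disjoint from $J$. Join $P_0$ to $J$ by a band in $\mathcal B\setminus K$ which crosses $\partial\mathcal B'$ once, and which avoids the twist regions and the interior of a spanning disk for $P_0$ in $\mathcal B'\setminus K$. The band sum of $J$ and $P_0$ is isotopic to $J$ in the complement of $K$. So the band sum $J'$ of $J$ and $P_q$ is obtained from $J$ by a twisting. This twisting is local, because $P_q$ is unknotted and the band crosses $\partial\mathcal B'$ once.

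The annulus from $J$ to $J'$ is isotopic to the birth of $P_0$, followed by the twisting of $P_0$ into $P_q$, followed by the band. Hence $c$ factors, up to homotopy, through a map
\[
c'\colon C(Y,K\cup J)\to C(Y,K\cup J\cup P_q).
\]
By (P3), the $\delta$-degree of $c'$ does not depend on $q$. Replace the target by a homotopy equivalent graded free complex whose differential vanishes modulo $\mathfrak m$. By the K\"unneth formula \cite{OS08}, its generators form a basis of $\widehat{\mathit{HFL}}(Y,K\cup J)\otimes\widehat{\mathit{HFL}}(T_q)$. So they satisfy $\delta\geq q-q_0$, for a constant $q_0$. The source has a fixed finite set of generators, and each of the four variables lowers $\delta$ by $1$. Therefore the entries of $c'$ lie in $\mathfrak m^d$ once $q$ is large.
\end{proof}

\subsection{Killing a class by twisting}

\begin{proposition}\label{prop:one}
Let $\xi\in H(Y_j,J;E)$, and suppose that $F_{Z_j,\s}(\xi)=0$ for all $\s\in\Spc(Z_j)$. Then $c(\xi)=0$ for some local twisting.
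\end{proposition}

\begin{proof}
\emph{Step 1: finite coefficients.} The module $E$ is the union of its finite submodules, so $\xi$ comes from a class with coefficients in one of them. Only finitely many $F_{Z_j,\s}$ are nonzero on that class, and each of these images vanishes in a larger finite submodule. We may therefore assume that $\xi\in H(Y_j,J;M)$ with $M$ finite, and that all $F_{Z_j,\s}(\xi)$ vanish with coefficients in $M$.

\emph{Step 2: lowering the framing.} The union $G_j\cup Z_j$ is $Z_{j-1}\#\CPb$, with the exceptional sphere disjoint from the annulus. We can choose generators $\zeta_j\in H_2(Z_j)$ so that $\zeta_j-\zeta_{j-1}$ is the exceptional class. Label $\Spc(Z_j)$ by integers $s$, with $\langle c_1,\zeta_j\rangle=2s+j$, and put $F_j(t)=\sum_st^sF_{Z_j,s}$. By (P1) and (P5),
\[
F_j(t)\circ F_{G_j}=\theta(t)\,F_{j-1}(t),\qquad\theta(t)=\sum_{i\in\mathbb Z}(UV)^{i(i+1)/2}\,t^i .
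\]
Here $\theta(t)\equiv1+t^{-1}$ modulo $UV$, and $UV$ is nilpotent on $M$. Filtering by powers of $UV$, we see that $\theta(t)$ acts injectively on $H(Y,J;M)[t,t^{-1}]$.

Since $F_j(1)\xi=0$, Proposition \ref{prop:triangle} gives $\xi=F_{G_j}(\xi')$ for some $\xi'$. Then $\theta(t)F_{j-1}(t)\xi'=F_j(t)\xi=0$. So $\xi'$ is killed by every $F_{Z_{j-1},s}$, and we can repeat the argument. It follows that for all large $m$,
\[
\xi=F_{G_j}\circ\dots\circ F_{G_{-m+1}}(\eta)\qquad\text{for some }\eta\in H(Y_{-m},J;M).
\]

\emph{Step 3: large surgery.} Fix such an $m$ for which Proposition \ref{prop:large} holds. The finite sum
\[
\eta'=\sum_{i\geq0}(UV)^i\eta\otimes(uv)^{-i-1}\ \in\ H(Y_{-m},J;M)\otimes_\F E'_0
\]
is killed by $uv+UV$. By the exact sequence of the mapping cone, it is the image under $\mathcal D$ of a class in the diagonal summand. Proposition \ref{prop:large} now gives
\[
\eta'=\sum_{\mathfrak x}\mathcal D\,F_{W_m,\mathfrak x}(\omega_{\mathfrak x})
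\]
for finitely many classes $\omega_{\mathfrak x}\in H(Y,K\cup J;M\otimes_\F E')$. Choose $d$ so that $\mathfrak m^d$ kills cycles representing all the $\omega_{\mathfrak x}$. The twisting of Lemma \ref{lem:nil} then has $c(\omega_{\mathfrak x})=0$ for all $\mathfrak x$.

All the cobordisms used above are products outside a thin neighborhood of $K$, so their maps commute with $c$. Hence $c(\eta')=0$. The coefficient of $(uv)^{-1}$ gives $c(\eta)=0$, and therefore $c(\xi)=0$.
\end{proof}

Note that $m$ is chosen for $J$ alone. We do not need it to be large for $J'$.

\begin{proposition}\label{prop:many}
Let $W\colon Y^0\to Y^b$ be obtained by attaching $2$-handles along a $b$-component link with exterior $\Omega$. Suppose that the boundary $Y^i$ after the first $i$ handles is a homology sphere, for $0\le i\le b$. Let $J\subset\Omega$ be a knot, and let $\Xi\subset H(Y^0,J;E)$ be a finite set of classes killed by $F_{W,\s}$ for every $\s$. Then there is a twisting $J\rightsquigarrow J'$ in $\Omega$ such that $c(\Xi)=0$ and $J'$ is isotopic to $J$ in $Y^b$.
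\end{proposition}

\begin{proof}
Let $W^i\colon Y^{i-1}\to Y^i$ be the $i$th handle. We prove the corresponding statement for $W^{i+1}\cup\dots\cup W^b$, with the same $\Omega$, by downward induction on $i$. The case $i=b$ is trivial. The hypothesis on a class is preserved by $c$, and twistings can be composed. So at each stage it is enough to treat one class.

Let $\xi\in H(Y^{i-1},J;E)$ be killed by all the maps of $W^i\cup\dots\cup W^b$. Only finitely many of the classes $F_{W^i,\s}(\xi)$ are nonzero. Since $Y^i$ is a homology sphere, (P1) shows that each of them is killed by all the maps of $W^{i+1}\cup\dots\cup W^b$. By induction, some twisting kills them all. After this twisting, we may assume that $F_{W^i,\s}(\xi)=0$ for every $\s$.

Now $W^i$ is the cobordism $Z_{\pm1}$ associated with its belt circle $K\subset Y^i$. Apply Proposition \ref{prop:one}, with a ball $\mathcal B$ disjoint from the other surgery tori. This ball persists in $Y^b$, so the isotopy class of the knot in $Y^b$ does not change.
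\end{proof}

\section{Computing the ideal}\label{sec:proof}

\subsection{A handle decomposition}
To use Proposition \ref{prop:many}, we put the $1$- and $3$-handles of $X$ into two homology balls. We must do this in a way that keeps control of their Floer theory.

\begin{lemma}\label{lem:handles}
There is a blow-up $\pi\colon\widetilde X\to X$ at finitely many distinct points, and a decomposition $\widetilde X=Q_0\cup W\cup Q_1$, such that:
\begin{enumerate}
\item $Q_0$ and $Q_1$ are homology balls, and $W\colon Y^0=\partial Q_0\to Y^b=-\partial Q_1$ is as in Proposition \ref{prop:many};
\item $\pi(Q_0)$ lies in the interior of a ball in $X$;
\item $Q_1$ lies in the interior of a blown-up ball in $\widetilde X$.
\end{enumerate}
If $X$ has a handle decomposition without $1$-handles, we may take $Q_0$ to be a ball disjoint from the exceptional spheres.
\end{lemma}

\begin{proof}
Take a handle decomposition with one $0$-handle and one $4$-handle. Let $H$ be the union of the $0$-handle and the $k$ $1$-handles. We describe a construction which applies whenever $X$ is built from $H$, a set $\mathcal H$ of $2$-handles whose cores generate $H_2(X,H)$, and further handles of index at least $2$.

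Choose a ball $B$ containing $H$ in its interior. The subgroup $H_2(B,H)\subset H_2(X,H)$ maps isomorphically to $H_1(H)$. After slides within $\mathcal H$, there are thus $k$ handles whose cores $\Delta_1,\dots,\Delta_k$ represent a basis of $H_2(B,H)$. Write $\Delta=\bigcup\Delta_i$.

Both $B\setminus H$ and $X\setminus H$ are simply connected, by general position. So $\partial\Delta_i$ bounds an immersed disk $\Delta_i'$ in $B\setminus H$, and the sphere $\Delta_i-\Delta_i'$ is null-homologous in $X$. The kernel of $H_2(X\setminus H)\to H_2(X)$ is generated by the belt spheres of the $1$-handles. After adding copies of these to $\Delta_i'$, the Hurewicz theorem shows that $\Delta_i$ and $\Delta_i'$ are homotopic in $X\setminus H$ relative to the boundary. After adding local kinks to $\Delta_i'$, they are regularly homotopic.

A generic regular homotopy from $\Delta$ to $\Delta'=\bigcup\Delta_i'$ can be arranged as finger moves followed by Whitney moves \cite[Chapter 1]{FQ}, \cite[Section 4]{Qui}. So there is a system $\Delta''$, obtained from $\Delta$ by finger moves, which is ambient isotopic relative to $H$ to one obtained from $\Delta'$ by finger moves. The ball $B$ and the arcs guiding the latter moves lie in a larger ball. Hence $H\cup\Delta''$ lies in the interior of a ball.

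The complement of a neighborhood of $H\cup\Delta$ is built on its boundary from handles of index at least $2$. So the arcs guiding the finger moves on $\Delta$ can be pushed into this boundary, and then off the belt circles and into a collar of $\partial H$. We may therefore assume that $\Delta''$ agrees with $\Delta$ outside the collar, and that inside the collar it is the trace of a sequence of crossing changes of $\partial\Delta$, each followed by its inverse.

Blow up the double points of $\Delta''$. Blowing up the trace of a crossing change adds a $(-1)$-framed $2$-handle along a crossing circle, and turns the trace into product annuli. So the blow-up has a handle decomposition in which $\mathcal H$ has been enlarged, and the proper transforms of the disks $\Delta''$ are the cores of $k$ of its handles. Let $Q$ be the union of $H$ with these $k$ handles, taken thin. It is a homology ball, and its image in $X$ lies in the interior of a ball. This completes the construction.

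Apply it first with $\mathcal H$ the set of all $2$-handles. We get $Q_0$ in a blow-up $X'$ of $X$; when $k=0$, we simply have $Q_0=H$. Now turn the decomposition of $X'$ upside down, and let $\mathcal H$ consist of the $2$-handles outside $Q_0$. The hypothesis holds because $Q_0$ is a homology ball. We get $Q_1$, disjoint from $Q_0$ and satisfying (3). The new blow-ups take place in a collar that avoids $Q_0$ and the earlier exceptional spheres.

The remaining $2$-handles form $W$. Blow up once more inside $W$, away from the exceptional spheres. The intersection form of $W$ is now unimodular, odd and indefinite, so we can diagonalize it by handle slides. All the intermediate boundaries are then homology spheres.
\end{proof}

We fix this decomposition, and regard $H_2(X)$ as a summand of $H_2(\widetilde X)$. For a knot $J$ in a homology sphere $Y$, there is a unique bidegree-preserving $R^\infty$-linear isomorphism $\eps_J\colon H(Y,J;R^\infty)\to R^\infty$. Put $I(J)=\eps_J(\mathit{HFL}^-(Y,J))$. For $Y=S^3$ this is the ideal defined in the introduction.

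\begin{lemma}\label{lem:absorb}
Suppose $J\subset Y^0$ bounds a disk $D\subset\widetilde X\setminus Q_0$ in the class $\alpha$. Let $B\subset X$ be a ball containing $\pi(Q_0)$ and the blown-up points in its interior, and suppose that $\partial B$ meets $D$ transversely in a nonempty link. Put $N=\pi^{-1}(B)$ and $\Sigma=D\setminus N$. For $\ft\in\Spc(N)$, let $\Psi_\ft\colon C(Y^0,J)\to C_\Sigma$ be the map of $(N\setminus Q_0,D\cap N)$. Then
\[
F_{\widetilde X\setminus Q_0,D,\s\#\ft}\simeq F_{X,\Sigma,\s}\circ\Psi_\ft,\qquad \eps\circ\Psi_\ft=(UV)^{p(\ft)}\eps_J .
\]
In particular, $I(J)\subset I(X,\alpha)$.
\end{lemma}

Such a ball $B$ exists by Lemma \ref{lem:handles}(2), after an isotopy of $D$ if necessary.

\begin{proof}
The first formula is (P1). The surface $D\cap N$ is null-homologous, because $\alpha$ is orthogonal to the exceptional classes. So (P3) and \eqref{eq:gr} show that $\Psi_\ft$ has bidegree $(-2p(\ft),-2p(\ft))$.

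Glue a model for $\Sigma$ to $(N\setminus Q_0,D\cap N)$. The result is a disk with one dividing arc, in a manifold with $b_1=b^+=0$. By (P2) and (P4), $\eps\circ\Psi_\ft$ is an isomorphism on $H(Y^0,J;R^\infty)$. Its bidegree then gives the second formula. For the last claim, take $p(\ft)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proposition}\label{prop:real}
Some knot $J'\subset Y^0$ bounds a disk in $\widetilde X\setminus Q_0$ in the class $\alpha$ and satisfies $\mathfrak a\subset I(J')$.
\end{proposition}

\begin{proof}
By passing a small unknot through the belt circles of $W$, we can find an unknot $J\subset Y^b$ with any prescribed linking numbers with them. We regard $J$ as a knot in the common exterior $\Omega$, and hence in $Y^0$. The product annulus in $W$ and a standard disk $D_1\subset Q_1$ form a disk $D$. The cocores give a basis of the unimodular lattice $H_2(\widetilde X)$, so we can choose the linking numbers to make $[D]=\alpha$.

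Let $C=C(Y^0,J)$. Choose cycles $x\in C^V$ and $y\in C^U$ of bidegree $(0,0)$ whose reductions at $V=1$ and $U=1$ represent the relative invariant $F^-_{Q_0}(1)$. By (P4), $\eps_J(x)=\eps_J(y)=1$. So there is a \v Cech cycle $(x,y,h)$. By Lemma \ref{lem:absorb} and Proposition \ref{prop:mixed},
\begin{equation}\label{eq:total}
F_{\widetilde X\setminus Q_0,D,\s\#\ft}[h]=(UV)^{p(\ft)}\,e(\s,\alpha).
\end{equation}

Let $F\colon C\to C(Y^b,J)$ be the map of the annulus in $W$, for the $\Spc$ structure $\s\#\ft$. We claim that $\mathfrak a$ kills $F[h]$.

By Lemma \ref{lem:handles}(3), $\widetilde X\setminus Q_1$ has a closed connected summand with $b^+>0$. The relative invariant of the punctured summand is zero by (P4), because $\mathit{HF}^-(S^3)$ has no torsion. Hence $F^-_{\widetilde X\setminus Q_1}(1)=0$ in every $\Spc$ structure. By (P2), we can write $Fx=\partial x'$ and $Fy=\partial y'$, with $x'\in C^V(Y^b,J)$ and $y'\in C^U(Y^b,J)$.

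The knot $J$ is trivial in $Y^b$, and the correction term of $Y^b$ is zero because $Y^b$ bounds a homology ball \cite{OS03}. So there is a cycle $\tau\in C(Y^b,J)$ of bidegree $(0,0)$ which generates $H(Y^b,J;R^\infty)$. The cycle $Fh+x'+y'$ is homologous to $\rho\tau$ for some $\rho\in R^\infty$, and therefore
\[
F[h]=[\rho\tau]\in H(Y^b,J;E).
\]
By (P2)--(P4), $F_{Q_1,D_1}(\tau)=1$. So the image of $\rho$ in $E$ is the element \eqref{eq:total}. For $r\in\mathfrak a$ we conclude that $r\rho\in R^U+R^V$, and thus $rF[h]=0$. This proves the claim.

Let $r_1,\dots,r_\ell$ be monomials generating $\mathfrak a$. Every $\Spc$ structure on $W$ has the form $\s\#\ft$, so Proposition \ref{prop:many} applies to the classes $r_i[h]$. We obtain a twisting $J\rightsquigarrow J'$ in $\Omega$ with $r_i[c(h)]=0$ for all $i$. The knot $J'$ is trivial in $Y^b$ and homologous to $J$ in $\Omega$, so it too bounds a disk in the class $\alpha$. Finally, $\eps_{J'}(c(x))=1$. Lemma \ref{lem:lift}, applied to $(c(x),c(y),c(h))$, shows that $r_i\in I(J')$ for all $i$.
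\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:real}, Lemma \ref{lem:absorb} and Corollary \ref{cor:upper} give
\[
\mathfrak a\subset I(J')\subset I(X,\alpha)\subset\mathfrak a. \qedhere
\]
\end{proof}

\subsection{Knots in $S^3$}

\begin{proof}[Proof of the first two assertions of Theorem \ref{thm:knots}]
If $J$ represents $\alpha$, its disk is the surface of a simple filling, on which $\eps=\eps_J$. So $I(J)\subset I(X,\alpha)$.

Now suppose $X$ has no $1$-handles, and take $Q_0$ to be a ball. Let $J'$ be the knot of Proposition \ref{prop:real}, and let $D$ be its disk, made transverse to the exceptional spheres. Join these spheres to $Q_0$ by arcs missing $D$, and let $N=\pi^{-1}(B)$ be a thin neighborhood of the resulting union. Then $D\cap N$ consists of a collar of $J'$ and some small disks, so $\Sigma=D\setminus N$ is connected.

We may take $B$ as the $0$-handle of $X$. By general position, $\Sigma$ misses the $3$- and $4$-handles and meets the $2$-handles in parallel copies of their cores. The rest of $\Sigma$ is a connected surface in a collar $\partial B\times[0,1]$. Arrange its critical points so that the minima come first, then the saddles as disjoint bands in one level, and then the maxima.

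By connectedness, some of the dual bands join all the circles just above the saddles in the pattern of a tree. Move the corresponding saddles above the others. The level sphere just below them bounds a ball $B^+\supset B$, and $D^+=\Sigma\setminus B^+$ is a disk. Its boundary $J$ represents $\alpha$.

Isotope the dividing arc of $D$ to cross $D^+$ in one arc, and apply Lemma \ref{lem:absorb} to $B^+$. We get $I(J')\subset I(J)$. Since $I(J')=I(X,\alpha)$, the knot $J$ satisfies $I(J)=I(X,\alpha)$.
\end{proof}

\section{Example calculations and exotic smooth structures}\label{sec:ex}

Call $\s$ \emph{basic} if $\Phi(\s)\neq0$. There are finitely many basic structures, and their set is invariant under conjugation \cite{OS06}. We will use the identity
\begin{equation}\label{eq:n}
n(\s-\alpha)=n(\s)+\tfrac12\bigl(\alpha^2-\langle c_1(\s),\alpha\rangle\bigr).
\end{equation}

\begin{proposition}\label{prop:simple}
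Suppose that $\Phi\not\equiv0$, that $X$ has simple type, and that $\alpha^2+\|\alpha\|=2g-2>0$. Then
\[
I(X,\alpha)=(U^g,\,UV,\,V^g).
\]
\end{proposition}

\begin{proof}
If $\s\in S(\alpha)$, then $\s$ or $\s-\alpha$ is basic. In the first case, \eqref{eq:n} shows that $\s$ contributes an ideal $(U,V^j)$ with $j\leq g$. The value $j=g$ occurs. Indeed, a basic $\s$ with $\langle c_1(\s),\alpha\rangle=-\|\alpha\|$ has $n(\s-\alpha)=g>1$, so that $\s-\alpha$ is not basic. By symmetry, the second case contributes $(U^g,V)$. Finally, $(U,V^g)\cap(U^g,V)=(U^g,UV,V^g)$.
\end{proof}

The least power of $V$ in this ideal is $V^g$. This proves the last assertion of Theorem \ref{thm:knots}.

For example, the $K3$ surface has a handle decomposition without $1$-handles, and its only basic structure is the spin structure \cite{OSsymp}. So every class of square $2g-2>0$ has the ideal $(U^g,UV,V^g)$, and is represented by a knot with $V_0=1$ and $\nu^+=g$.

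\begin{proof}[Proof of Theorem \ref{thm:exotic}]
Let $\nu(\alpha)$ be the least $b\geq0$ with $V^b\in I(X,\alpha)$. By Theorem \ref{thm:main}, it is the maximum of $n(\s-\alpha)$ over $\s\in S(\alpha)$, or $0$ if $S(\alpha)$ is empty. If $\Phi\equiv0$, then $\nu\equiv0$.

Suppose $\Phi\not\equiv0$, and let $\alpha\neq0$ satisfy $\alpha^2\geq0$. For large $k$, no two basic structures differ by $k\alpha$. The structures $\s$ with $\s-k\alpha$ basic make a bounded contribution to $\nu(k\alpha)$. Applying \eqref{eq:n} to the basic $\s$, we find
\[
\nu(k\alpha)=\tfrac12\bigl(k^2\alpha^2+k\|\alpha\|\bigr)+O(1)\qquad\text{as }k\to\infty .
\]
Hence $\nu\not\equiv0$, and $\nu$ determines $\|\alpha\|$. This proves the first two assertions.

For $m\geq1$, let $X_m$ be the result of knot surgery on a fiber $T$ of the elliptic $K3$ surface, using the torus knot $T_{2,2m+1}$. It is homeomorphic to $K3$ \cite{FS}. Knot surgery multiplies the mod $2$ mixed invariant by the Alexander polynomial, with the variable acting on first Chern classes by $2PD[T]$; see \cite[Theorem 3.1]{Mark} and \cite{JZ}. All the coefficients of the Alexander polynomial of $T_{2,2m+1}$ are $\pm1$. So the basic structures of $X_m$ have $c_1=2iPD[T]$ with $|i|\leq m$, and $\|\alpha\|=2m\,|[T]\cdot\alpha|$.

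The class $[T]$ is primitive, so there is a class $\alpha$ with $[T]\cdot\alpha=1$. Adding a multiple of $[T]$, we can arrange $\alpha^2\geq0$. The least positive value of $\|\alpha\|$ on classes of non-negative square is therefore $2m$. Thus the modules of the manifolds $X_m$ are pairwise non-isomorphic.
\end{proof}

\begin{remark}
For some exotic pairs, the intersection form is not needed to tell the modules apart. The manifold $\#^3\mathbb{CP}^2\,\#^{20}\,\CPb$ has $\Phi\equiv0$, since it has an admissible cut along $S^3$. So each summand $\FL(X,\alpha)$ of its module admits a bidegree-preserving surjection onto $R$. The homeomorphic manifold $K3\#\CPb$ has $\Phi\not\equiv0$ and simple type, by the blow-up formula of \cite{OS06}. By Proposition \ref{prop:simple}, none of its summands with $\alpha^2>0$ admits such a surjection.
\end{remark}

\end{document}
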